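\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ \ }

\begin{document}

\begin{center}
{\Large\bf The Space-Time Positive Mass Theorem\\[2pt] via Tilted Graphs and Proper Maps}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

This paper gives a short proof of the inequality $E\ge|P|$ for asymptotically flat initial data sets of any dimension $n\ge3$ which obey the dominant energy condition. This is the main theorem of Lohkamp's paper [L2]. Apart from standard elliptic estimates, the only substantial result we quote is the classical partial regularity theorem for minimizing boundaries.

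\head{Known Cases} The subject goes back to Schoen and Yau [SY1], [SY2] and, for spin manifolds, to Witten [W]. Dimensions $\le7$ were settled by Eichmair [E] and by Eichmair, Huang, Lee and Schoen [EHLS]. In higher dimensions the hypersurfaces used in these arguments can be singular. Lohkamp [L2] approaches this problem with skin structures, and Schoen and Yau [SY3] with minimal slicings.

Following work of Bi, Hao, He, Shi and Zhu [BHHSZ], Brendle and Wang [BW1] proved the Riemannian theorem in all dimensions. They blow up the singular set conformally, using a bound for its Minkowski dimension. Space-time versions followed in [BW2], [HKLZ] and [Ts]. The route to $E\ge|P|$ in [HKLZ] has four stages: the density theorem of [EHLS], the boost theorem [CO] for the Einstein equations, a reduction by Jang's equation, and the Riemannian theorem. Further Riemannian obstructions in all dimensions are obtained in [BZ], [WWXZ], [Bi] and [O].

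\head{General Case} We use no density theorem, no boost theorem and no earlier positive mass theorem. Two observations make this possible.

First, a Jang graph which is asymptotic to a \emph{tilted} plane detects $E+\langle\xi_0,P\rangle$, where $\xi_0$ is any prescribed vector of length $<1$. One smooth graph over a compact domain therefore does the work of the boost.

Second, the data for \emph{all} steps of the dimension descent can be kept in one proper map $h$ to $\R^n$. The topological information is then the number of zeros of $h$. A singular set generically contains no zero, so it can be removed by making $|h|$ infinite around it. The metric is left unchanged, the Hausdorff dimension bound suffices, and no singular set is carried into the next step.

\head{Sources} Several ingredients are borrowed. The weighted descent and the capillary Jang equation are due to Schoen and Yau, and $\mu$-bubbles to Gromov [G]. Flattening the end is Lohkamp's idea [L1]. Shielding comes from Lesourd, Unger and Yau [LUY], and its use on a capillary Jang graph from [BW2]. Wang and Yau [WY] use non-constant boundary values for Jang's equation to represent different observers. The plan of discarding the singular set at each step is that of [BHHSZ], [BW1]. The closest relative of our Theorem 2 is the comparison theorem of [WWXZ]. It involves the trace norm for a map of the boundary to a sphere, and is proved with capillary hypersurfaces and Assouad dimension bounds. Hardy inequalities near the singular set occur in [L2] and in [Bi], where the kernel of our Ch.\,\ref{shield} also appears.

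\subsection{Energy, Momentum and Constraints}

We write $S$ for scalar curvature.

\begin{definition}
An \textbf{initial data set} $(M^n,g,k)$ consists of a manifold without boundary, a $C^{2,\alpha}$ metric $g$ and a symmetric $C^{1,\alpha}$ tensor $k$. We put
\[2\mu=S-|k|^2+(\tr k)^2,\qquad J=\dv k-d\tr k .\]
The \textbf{dominant energy condition (DEC)} is the inequality $\mu\ge|J|$.
\end{definition}

\begin{definition}
The data are \textbf{asymptotically flat} if, outside a compact set, $M$ is the exterior of a ball in $\R^n$, on which
\[g-g_{Eucl}\in C^{2,\alpha}_{-q},\qquad k\in C^{1,\alpha}_{-q-1},\qquad \tfrac{n-2}2<q<n-2,\]
and if the following limits exist. With $c_n=(n-1)\,Vol(S^{n-1})$, the \textbf{energy} and \textbf{momentum} are
\[E=\lim_{R\to\infty}\frac1{2c_n}\int_{|x|=R}(\p_ig_{ij}-\p_jg_{ii})\,\nu^j,\qquad
P_i=\lim_{R\to\infty}\frac1{c_n}\int_{|x|=R}\big(k_{ij}-(\tr k)g_{ij}\big)\nu^j .\]
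\end{definition}

We write $r=|x|$, and $M_R$ for the compact region bounded by $\{r=R\}$.

\subsection{The Space-Time Positive Mass Theorem}

\begin{theorem}[Space-Time Positive Mass Theorem]
Every asymptotically flat initial data set of dimension $n\ge3$ with the DEC has $E\ge|P|$.
\end{theorem}

We deduce this from an obstruction which involves no asymptotic flatness. Let $\|\cdot\|$ be the trace norm of a linear map, the sum of its singular values.

\begin{definition}
Let $(X^n,g)$, $n\ge0$, be a Riemannian manifold without boundary. It need not be complete, connected or orientable. For a function $u>0$ and a map $h:X\to\R^n$ we put
\[S_u=S-4\,\Delta u/u,\qquad V(h)=|h|^2-2\,\|dh\| .\]
The map $h$ is \textbf{tame} if it is proper and $\|dh\|/|h|^2\to0$ as $|h|\to\infty$. We call $(X,g,u,h)$, with $g,u\in C^2$ and $h\in C^1$, a \textbf{positive well} if $h$ is tame, its degree mod $2$ is odd, and
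\[S_u+V(h)>0\quad\mbox{on }X.\]
\end{definition}

\begin{theorem}[Non-Existence of Positive Wells]
There is no positive well in any dimension.
\end{theorem}

The borderline case is the harmonic oscillator: on $\R^n$, the choice $h=2x$, $u=e^{-|x|^2/2}$ gives $S_u+V(h)=0$. On spin manifolds, $S+V(h)$ is the lower bound suggested by the Lichnerowicz formula for a Dirac operator with a Callias potential [Ca].

\subsection{Outline of the Argument}

\head{Reduction to Positive Wells} Suppose that $E<|P|$. In Ch.\,\ref{red} we solve a capillary Jang equation on $M_{4R}$ with linear boundary values, and cut everything off to flat data on an annulus. The inequality $E<|P|$ turns into positive average curvature on this annulus. We take $h$ linear outside the annulus and with constant direction inside it. The term $|h|^2$ then absorbs the errors caused by the capillarity, so no strict form of the DEC is needed.

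\head{Descent} In Ch.\,\ref{desc} we use the last component of $h$ as the prescribed mean curvature of a minimizing boundary. The other components make its regular part into a positive well of one dimension less, once the singular set is shielded. Stability gives an inequality with the gradient term $2|\nabla\psi|^2$, while a positive well only requires one with $4|\nabla\psi|^2$. The difference pays for the shield.

\section{Reduction to Positive Wells}\label{red}

We collect three elementary tools, construct the tilted graph, and turn it into a positive well.

\subsection{Basic Identities}

\head{A. Weights} The following is the familiar argument of [FS].

\begin{lemma}[Weights from Quadratic Forms]\label{weight}
Let $g\in C^{2,\alpha}$, let $V$ be locally Lipschitz, and let $\kappa>0$ be a continuous function. Suppose that
\[\int_X4|\nabla\psi|^2+(S+V)\psi^2\ge\int_X\kappa\,\psi^2\quad\mbox{for all }\psi\in C_c^\infty(X).\]
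Then $S_u+V>0$ for some positive $u\in C^2(X)$.
\end{lemma}

\begin{proof}
Decreasing $\kappa$, we may take it smooth. On a compact component let $u$ be the first eigenfunction of $L=-4\Delta+S+V-\kappa$. On a non-compact component take the first Dirichlet eigenfunctions of an exhaustion, normalized at a point. Their eigenvalues are non-negative and decreasing. By the Harnack and Schauder estimates, a subsequence converges to some $u>0$. In both cases $Lu\ge0$.
\end{proof}

\head{B. Rescaling Maps} A linear map of rank one has trace norm equal to its operator norm. Hence, for a map $v$ and a function $\delta>0$,
\begin{equation}\label{quot}
\|d(v/\delta)\|\le\frac{\|dv\|}{\delta}+\frac{|v|\,|\nabla\delta|}{\delta^2}.
\end{equation}

\head{C. Graphs} For a $C^3$ function $f$ on an initial data set put
\[W=\sqrt{1+|df|^2},\qquad\varphi=1/W,\qquad\xi=\nabla f/W,\qquad\bar g=g+df^2 .\]
We identify $(M,\bar g)$ with the graph of $f$ in $M\times\R$, and bars refer to $\bar g$. Note that $\bar g^{-1}=g^{-1}-\xi\otimes\xi$, $\bar\nabla f=\varphi\xi$ and $|\bar\nabla f|<1$. Let $\nu=(\xi,-\varphi)$ be the downward normal, $A=\nabla\nu$ and $H=\tr A$. Pull $k$ back to $M\times\R$, and let $k^\top$ be its restriction to the graph. We set
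\[\theta=\theta(f)=H+\tr k^\top=\bar g^{ij}\big(\nabla_{ij}f/W+k_{ij}\big).\]
Let $Y$ be the tangent field dual to $k(\nu,\cdot)$, and let $Z=\bar\nabla\log\varphi-Y$.

\begin{lemma}[Schoen--Yau Identities {[SY2]}]
With $Q=-|A|^2-\Ric(\nu,\nu)+\nu(\tr k)-(\nabla_\nu k)(\nu,\nu)$ we have
\begin{equation}\label{jac}
\varphi\,\xi(\theta)=-\bar\Delta\varphi+2\langle Y,\bar\nabla\varphi\rangle+Q\varphi ,
\end{equation}
\begin{equation}\label{sy}
\bar S\ge F+2\,\overline{\dv}Z+2|Z|^2,\quad\mbox{where } F=2\mu+2J(\xi)+2\xi(\theta)-2\theta\tr k .
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may take everything smooth. The right side of (\ref{jac}) is the first variation of $\theta=H+\tr k-k(\nu,\nu)$ in the direction $\varphi\nu$. The vertical translation $-\p_t=\varphi\nu-\bar\nabla f$ does not change $\theta$. This proves (\ref{jac}).

Next we use the Gauss equation $2|A|^2+2\Ric(\nu,\nu)=S-\bar S+|A|^2+H^2$ and
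\[\overline{\dv}Y=J(\nu)+\nu(\tr k)-(\nabla_\nu k)(\nu,\nu)+\langle k^\top,A\rangle-Hk(\nu,\nu).\]
With the definition of $\mu$ they give
\[2Q=\bar S-2\mu-2J(\xi)+2\,\overline{\dv}Y-2|Y|^2-|A+k^\top|^2+2\theta\tr k-\theta^2 .\]
Inserting this in (\ref{jac}) yields $\bar S=F+2\,\overline{\dv}Z+2|Z|^2+|A+k^\top|^2+\theta^2$.
\end{proof}

\subsection{Tilted Graphs}

Let $(M,g,k)$ be asymptotically flat. Fix $a\in\R^n$ and a smooth function $\ell$ on $M$ with $\ell=\langle a,x\rangle$ near infinity.

\begin{proposition}[Tilted Jang Graphs]\label{jang}
For large $R$ and $0<\tau\le R^{-n}$, the problem
\begin{equation}\label{cap}
\theta(f)=\tau\,(f-\ell)\ \mbox{ on }M_{4R},\qquad f=\ell\ \mbox{ on }\p M_{4R}
\end{equation}
has a solution which is $C^{3,\alpha}$ in the interior. With $C$ independent of $R$ and $\tau$, it satisfies
\begin{equation}\label{decay}
|\p^j(f-\ell)|\le C\,R^{1-q-j}\quad\mbox{on }\{R\le r\le2R\},\quad 0\le j\le3 .
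\end{equation}
\end{proposition}

\begin{proof}
\textbf{Barriers.} Fix $q'\in(q,n-2)$. On $\{r_0<r\le4R\}$ consider
\[\beta=\Lambda\,(r-r_0)^{-q},\qquad b(r)=\int_r^{4R}\beta,\qquad f_\pm=\ell\pm b,\]
and let $\bar g,W$ refer to $f_\pm$. Since $|\xi|<1$, we have $\tr_{\bar g}\nabla^2r\ge(n-2)/r-Cr^{-1-q}$. Also $|\nabla^2\ell|+W|k|\le C(1+\beta)r^{-1-q}$. Fixing $r_0$ large, we obtain
\[\pm W\,\theta(f_\pm)\le\frac\beta r\Big(\frac{q\,r}{r-r_0}\,|dr|^2_{\bar g}-q'+\frac C\Lambda\Big).\]
As $|dr|_{\bar g}\le|dr|_g\to1$, the first term in the bracket is at most $(q+q')/2$ beyond some radius $r_1$ independent of $\Lambda$. For $r\le r_1$ we use $\beta|dr|_{\bar g}\le|df_\pm|_{\bar g}+|d\ell|_g\le C$. This bounds the same term by $C\Lambda^{-2}r_1(r-r_0)^{2q-1}$, and $2q>1$. So we can fix $\Lambda$, independently of $R$, such that $\pm\theta(f_\pm)<0$.

Let $f$ solve (\ref{cap}). Since $b'\to-\infty$ at $r_0$, a positive supremum of $f-f_+$ would be attained at an interior point. There $0<\tau(f-\ell)=\theta(f)\le\theta(f_+)<0$, which is absurd. The same argument applies to $f_-$. Hence
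\begin{equation}\label{bar}
|f-\ell|\le b\quad\mbox{on }\{r_0<r\le4R\}.
\end{equation}

\textbf{Existence.} At an interior extremum of $f-\ell$ the equation gives $|f-\ell|\le C/\tau$. By (\ref{bar}), $|df|$ is bounded on the boundary. Since $\varphi\,\xi(f)=1-\varphi^2$, equations (\ref{jac}) and (\ref{cap}) give
\begin{equation}\label{grad}
\bar\Delta\varphi\le-\tau(1-\varphi^2)+C\varphi+C|\bar\nabla\varphi| .
\end{equation}
At an interior minimum of $\varphi$ this shows $\varphi\ge c(\tau)>0$. Thus $f$ is bounded in $C^1$. The H\"older estimates for the gradient and the Schauder estimates ([GT], Ch.\,13 and 6) bound it in $C^{2,\alpha}$, and give interior $C^{3,\alpha}$ regularity.

These bounds hold uniformly when $(k,\ell)$ is replaced by $(sk,s\ell)$, $0\le s\le1$. The linearized equation is invertible, as its zero order coefficient is $-\tau$. For $s=0$ we have the solution $f=0$, so the continuity method applies.

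\textbf{Decay.} Rescale lengths and $f$ by $1/R$. This replaces $\tau$ by $\tau R^2\le1$. On $\{1/2\le r\le4\}$, the norms $|g-g_{Eucl}|_{C^{2,\alpha}}$, $|k|_{C^{1,\alpha}}$ and, by (\ref{bar}), $|f-\ell|_{C^0}$ are now $O(R^{-q})$. There $H$ and the constant in (\ref{grad}) are bounded independently of $R$ and $\tau$.

We bound $|df|$ by Korevaar's method [K]. For $2/3\le|x_0|\le3$ put
\[\sigma=f-f(x_0)+1-C_0|x-x_0|^2,\qquad\eta=e^{K\sigma}-1,\]
with $C_0$ so large that $\sigma<0$ on $\p B_{1/6}(x_0)$. Since $H$ is bounded, so is $\bar\Delta\sigma$. The function $\eta/\varphi$ has a positive interior maximum on this ball. There (\ref{grad}) gives $\bar\Delta\eta\le C\eta+C|\bar\nabla\eta|$, and hence
\[K^2|\bar\nabla\sigma|^2\le C\,(1+K+K|\bar\nabla\sigma|).\]
For a fixed large $K$ this forces $|\bar\nabla\sigma|\le1/2$. But $|\bar\nabla\sigma|\ge\langle\bar\nabla\sigma,\bar\nabla f\rangle\ge1-\varphi^2-C\varphi$. So $\varphi\ge c$ at the maximum point, and therefore $W(x_0)\le C$.

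The equation is thus uniformly elliptic on $\{2/3\le r\le3\}$, and $df$ has uniform interior H\"older bounds. We write it as
\[\bar g^{ij}\p_{ij}(f-\ell)-\tau R^2W(f-\ell)=\bar g^{ij}\big(\Gamma_{ij}^m\p_mf-Wk_{ij}\big).\]
Two applications of the Schauder estimates give $|f-\ell|_{C^3}=O(R^{-q})$ on $\{1\le r\le2\}$. This is (\ref{decay}).
\end{proof}

\subsection{$E<|P|$ versus Positive Wells}

\begin{proposition}[Reduction of Theorem 1 to Theorem 2]\label{reduce}
If an asymptotically flat initial data set satisfies the DEC and $E<|P|$, then there is a positive well of the same dimension.
\end{proposition}

\begin{proof}
Choose $a$ such that $\xi_0=a/\sqrt{1+|a|^2}$ satisfies $E+\langle\xi_0,P\rangle<0$, and take $f$ from \ref{jang}. We shall fix constants $R,\ve,T,\tau$ in this order. All estimates are uniform in $\tau\le R^{-n}$.

\textbf{Flattening the End.} Let $\chi$ be a fixed cut-off function of $r/R$, equal to $1$ on $M_R$ and to $0$ for $r\ge2R$. Outside $M_R$ replace $(g,k,f)$ by
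\[\big(g_{Eucl}+\chi\,(g-g_{Eucl}),\ \chi\,k,\ \ell+\chi\,(f-\ell)\big).\]
From now on all quantities refer to these new data, and integrals and gradients refer to $\bar g$. The DEC and (\ref{cap}) still hold on $M_R$, and (\ref{sy}) holds everywhere. For $r\ge2R$ we have $F=0$ and $Z=0$. There $\bar g=|dy|^2$ for linear coordinates $y$ with $|y|^2=|x|^2+\langle a,x\rangle^2$.

With $L=3\sqrt{1+|a|^2}$ we divide $M$ into $M_R$ and the two regions
\[D=\{r\ge R,\ |y|\le LR\},\qquad O=\{|y|\ge LR\}\subset\{r\ge3R\}.\]
Multiply (\ref{sy}) by $\psi^2$, integrate by parts and use $2|Z|^2\psi^2-4\psi\langle Z,\nabla\psi\rangle\ge-2|\nabla\psi|^2$. For $\psi\in C_c^\infty(M)$ we get
\begin{equation}\label{split}
\int_M4|\nabla\psi|^2+\bar S\psi^2\ \ge\ \int_{M_R}F\psi^2+\int_D\big(2|\nabla\psi|^2+F\psi^2\big)+\int_O4|\nabla\psi|^2 .
\end{equation}

\textbf{The Annulus.} By (\ref{decay}), on $D$ we have $\xi-\xi_0=O(R^{-q})$, $\theta=O(R^{-1-q})$ and $\p\theta=O(R^{-2-q})$. Linearizing $\mu$ and $J$ at the Euclidean data, we find $F=O(R^{-2-q})$ and
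\[F=\p_jU^j+O(R^{-2-2q}),\qquad U^j=\p_ig_{ij}-\p_jg_{ii}+2\xi_0^i(k_{ij}-k_{ll}\delta_{ij})+2\theta\xi_0^j .\]
The field $U$ vanishes for $r\ge2R$. On $\{r=R\}$ we have $\theta=\tau(f-\ell)=O(R^{1-q-n})$. The volume form is $(1+O(R^{-q}))\sqrt{1+|a|^2}\,dx$. Since $2q>n-2$, the divergence theorem shows that
\[\int_DF\ \longrightarrow\ m:=-2c_n\sqrt{1+|a|^2}\,\big(E+\langle\xi_0,P\rangle\big)>0\quad\mbox{as }R\to\infty .\]
Write $\psi=t+\psi_0$ on $D$, with $t$ constant and $\int_D\psi_0=0$. As $D$ is the dilate by $R$ of a fixed connected domain, the Poincar\'e inequality gives, for large $R$,
\begin{align*}
\int_D2|\nabla\psi|^2+F\psi^2&\ge cR^{-2}\int_D\psi_0^2+\frac m2\,t^2-CR^{-2-q}\int_D\big(|t\psi_0|+\psi_0^2\big)\\
&\ge\frac c2R^{-2}\int_D\psi_0^2+\Big(\frac m2-CR^{n-2-2q}\Big)t^2 .
\end{align*}
We now fix $R$ large. Then, for some $\kappa_0>0$ independent of $\tau$,
\begin{equation}\label{ann}
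\int_D2|\nabla\psi|^2+F\psi^2\ge2\kappa_0\int_D\psi^2 .
\end{equation}

\textbf{The Map.} Choose a smooth $v:M\to\R^n$ which equals a constant unit vector $e$ on $M_R$ and equals $y$ on $O$. Fix $\ve>0$ such that $2\ve\|dv\|\le\kappa_0$ on $D$. By (\ref{decay}) there is a $T_0$, independent of $\tau$, with $|f|<T_0$ on $\p M_R$. Choose $T$ and a smooth $\delta_0:\R\to[0,1]$ with
\[\delta_0=1\mbox{ on }[-T_0,T_0],\qquad\{\delta_0>0\}=(-T,T),\qquad|\delta_0'|\le\ve/4 .\]
Put $\delta=\delta_0(f)$ on $M_R$ and $\delta=1$ elsewhere, and define
\[X=\{\delta>0\},\qquad h=\ve v/\delta .\]
This map is proper. Its degree is odd, since a large negative multiple of $e$ has a single, regular preimage. On $O$ we have $\|dh\|=n\ve$. On $X\cap M_R$ we have $\|dh\|\le|\delta_0'(f)|\,|h|^2/\ve$, and $\delta_0'(\pm T)=0$. So $h$ is tame.

\textbf{Positivity.} We add $\int V(h)\psi^2$ to (\ref{split}), for $\psi\in C_c^\infty(X)$, and examine the three regions.

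On $X\cap M_R$ we have $V(h)\ge|h|^2/2\ge\ve^2/2$. The DEC, (\ref{cap}) and $\xi(f)\ge0$ give
\[F\ge-2\tau|d\ell|_g-2\tau(T+|\ell|)\,|\tr k| .\]
We fix $\tau$ so small that $F+V(h)\ge\ve^2/4$ here.

On $D$ we have $V(h)\ge-\kappa_0$, which is absorbed by (\ref{ann}).

On $O$ consider the field $\Xi=\ve\big(1-(LR/|y|)^n\big)y$. It vanishes on $\p O$, has divergence $n\ve$, and satisfies $|\Xi|<|h|$. Hence
\[\int_O4|\nabla\psi|^2+V(h)\psi^2=\int_O|2\nabla\psi+\psi\,\Xi|^2+\big(|h|^2-|\Xi|^2\big)\psi^2 .\]

So $(X,\bar g)$ and $V(h)$ satisfy the hypothesis of \ref{weight}, which provides the weight $u$.
\end{proof}

\section{Bubbles in Positive Wells}\label{desc}

It remains to prove Theorem 2. In dimension $0$, a space with a map of odd degree is non-empty and $S_u+V(h)=0$, so there is no positive well. We show that a positive well $(X,g,u,h)$ of dimension $n\ge1$ produces one of dimension $d=n-1$. For $n=1$ the hypersurface below is a finite set, and all tangential terms are absent.

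The conditions on a positive well are open in the strong $C^2\times C^2\times C^1$ topology. So we may assume that $g$, $u$ and $h$ are smooth.

\subsection{Compact Models}

Write $h=(h',h_n)$ with $h'\in\R^d$. For $T>0$ the set $U=\{|h'|<T,\ |h_n|<T\}$ has compact closure. The formula
\[\Psi(z)=z\,\big(1-|z|^2/T^2\big)^{-2}\]
maps the open $T$-ball of any Euclidean space diffeomorphically onto the whole space. On $U$ we put
\[v=\Psi(h'),\qquad b=\Psi(h_n),\qquad\tilde h=(v,b).\]
Then $\tilde h:U\to\R^n$ is proper and has odd degree. Since $dh$ is bounded on $U$,
\begin{equation}\label{tame}
\|dv\|\le C\,(1+|v|^{3/2}).
\end{equation}

\begin{lemma}[Compact Model]\label{model}
For large $T$ we have $S_u+V(\tilde h)>0$ on $U$.
\end{lemma}

\begin{proof}
With $\sigma=|z|^2/T^2$ put $\Theta(z)=\sigma(1-\sigma)^{-4}$, an increasing function of $|z|$. Direct computation gives $|\Psi(z)|^2\ge(1+\Theta)|z|^2$, and $|d\Psi|\le1+6\Theta$ in the operator norm. Evaluate $\Theta$ at the longer of $h'$ and $h_n$, whose squared length is at least $|h|^2/2$. Then
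\[V(\tilde h)\ge V(h)+\Theta\cdot\big(|h|^2/2-12\,\|dh\|\big).\]
By tameness, the bracket is non-negative outside a compact set which does not depend on $T$. On that set $S_u+V(h)$ has a positive lower bound, and $\Theta\to0$ uniformly as $T\to\infty$.
\end{proof}

We fix such a $T$, and a smooth compact domain $N\subset X$ containing $\overline U$ in its interior. Put $\rho=u^2$.

\subsection{Stable Bubbles}

We use the following classical result. Existence follows from compactness in $BV$. For regularity see Federer [F] and Tamanini [T], and [Si] for variable coefficients. Smoothness of the regular part follows from Schauder theory.

\begin{proposition}[Partial Regularity]\label{gmt}
For smooth functions $\rho>0$ and $\hat b$ on $N^n$, the functional
\[\mathcal A(\Omega)=\int_{\p^*\Omega\,\cap\,\operatorname{int}N}\rho-\int_\Omega\rho\,\hat b\]
has a minimizer among the sets of finite perimeter. After a change of $\Omega$ on a null set, $\p\Omega\cap\operatorname{int}N$ is a smooth hypersurface with $\Omega$ on one side, away from a relatively closed singular set. This set has Hausdorff dimension $\le n-8$, and is empty for $n\le7$.
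\end{proposition}

For small $s>0$, let $\hat b$ be a smooth non-decreasing function of $h_n$ which equals $\Psi(h_n)$ where $|h_n|\le T-s$. Let $\Omega$ be a minimizer.

\begin{lemma}[Barriers]\label{barrier}
For small $s$, the points of $\overline U$ with $h_n\ge T-s$ are interior to $\Omega$. Those with $h_n\le-T+s$ are interior to its complement.
\end{lemma}

\begin{proof}
Let $p\in\overline U$ with $h_n(p)\ge T-s$. The constants below do not depend on $p$ or $s$. On the ball $B\subset N$ of radius $cs$ about $p$ we have $h_n\ge T-2s$, and so $\hat b\ge c's^{-2}$. The radial field $\xi=\nabla dist_p^2/(2cs)$ has length $\le1$ on $B$, is the outer normal on $\p B$, and satisfies $\dv(\rho\xi)\le C\rho/s$. The divergence theorem on $B\setminus\Omega$ gives
\[\mathcal A(\Omega\cup B)\le\mathcal A(\Omega)-\int_{B\setminus\Omega}\rho\,\big(c's^{-2}-Cs^{-1}\big).\]
For small $s$, the set $B\setminus\Omega$ is therefore null. The second claim follows by passing to complements.
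\end{proof}

Fix such an $s$. Let $\mathcal S$ be the set of singular points of $\p\Omega$ in $\overline U$, which is compact, and put $\Sigma=(\p\Omega\cap U)\setminus\mathcal S$. By \ref{barrier}, $\hat b=b$ near $\Sigma$. With the outer normal $\nu$, define
\[G=S_u+b^2+2\,\nu(b),\qquad S_u^\Sigma=S_\Sigma-4\,\Delta_\Sigma u/u .\]
The function $G$ is \emph{bounded} on $\Sigma$. So is the mean curvature, since the first variation gives $H=b-\nu(\log\rho)$.

\begin{lemma}[Stability]
For all $\psi\in C_c^\infty(\Sigma)$,
\begin{equation}\label{stab}
\int_\Sigma\rho\,\big(2|\nabla\psi|^2+S_u^\Sigma\,\psi^2\big)\ge\int_\Sigma\rho\,G\,\psi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\phi=\log\rho$, so that $S_u=S-2\Delta\phi-|\nabla\phi|^2$. The second variation of $\mathcal A$ gives
\[\int_\Sigma\rho\,|\nabla\psi|^2\ge\int_\Sigma\rho\,\big(|A|^2+\Ric(\nu,\nu)-\nabla^2\phi(\nu,\nu)+\nu(b)\big)\psi^2 .\]
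By the Gauss equation and $\Delta\phi=\Delta_\Sigma\phi+H\nu(\phi)+\nabla^2\phi(\nu,\nu)$, twice the bracket equals
\[S_u-S_u^\Sigma+|A|^2+(H+\nu(\phi))^2+2\,\nu(b)=G-S_u^\Sigma+|A|^2.\qedhere\]
\end{proof}

\begin{lemma}[Heredity]\label{her}
After subtracting a suitable small constant vector from $v$, there are constants $\kappa,c>0$ such that
\begin{enumerate}
\item $G+V(v|_\Sigma)\ge2\kappa$ on $\Sigma$,
\item $|v|\ge c$ on $\Sigma\cap\mathcal U$, for some neighborhood $\mathcal U$ of $\mathcal S$ in $N$,
\item $0$ is a regular value of $v|_\Sigma$ and has an odd number of preimages.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace norm of a linear map $I$ is the maximum of $\sum\langle Ie_i,e_i'\rangle$ over pairs of orthonormal bases. Taking $e_n=\pm\nu$, and the last coordinate vector for $e_n'$, we see that
\[\|d\tilde h\|\ge|\nu(b)|+\|d(v|_\Sigma)\| .\]
Hence $G+V(v|_\Sigma)\ge S_u+V(\tilde h)$. By \ref{model} and \ref{barrier}, this has a positive lower bound on each set $\Sigma\cap\{|v|\le const\}$. Where $|v|$ is large, $G+V(v|_\Sigma)\ge|v|^2/2$ by (\ref{tame}). Subtracting $y$ from $v$ lowers $V$ by at most $2|y||v|$. So (1) holds for $v-y$ whenever $y$ is small.

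Since $\mathcal H^d(\mathcal S)=0$, almost every $y$ lies outside $v(\mathcal S\cap U)$. By Sard's theorem we can also take it to be a regular value of $v$ and of $v|_\Sigma$. Then $h'\ne\Psi^{-1}(y)$ on the compact set $\mathcal S$, which gives (2).

The set $\Gamma=v^{-1}(y)\subset U$ is a $1$-manifold on which $b$ is proper. A regular value $t$ of $b|_\Gamma$ has an odd number of preimages, because $\tilde h$ has odd degree. The curve $\Gamma$ meets $\p\Omega$ only in $\Sigma$, and transversally. By \ref{barrier}, the subsets $\Gamma\cap\Omega$ and $\Gamma\cap\{b>t\}$ agree outside a compact part of $\Gamma$. Their numbers of boundary points are thus finite and have the same parity. This is (3).
\end{proof}

\subsection{Shielding the Singular Set}\label{shield}

From here on, $v$ denotes the map on $\Sigma$ given by \ref{her}, and derivatives are taken along $\Sigma$. The bound (\ref{tame}) remains valid. The only defect of $v$ is that it fails to be proper at $\mathcal S$. We repair this by dividing it by a function which vanishes around $\mathcal S$.

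\begin{proposition}[Shielding]\label{sh}
There are an open set $X'\subset\Sigma$ and a smooth function $\delta>0$ on it such that $v/\delta:X'\to\R^d$ is tame, has odd degree, and satisfies
\begin{equation}\label{goal}
\int_{X'}\rho\,\Big(4|\nabla\psi|^2+\big(S_u^\Sigma+V(v/\delta)\big)\psi^2\Big)\ge\kappa\int_{X'}\rho\,\psi^2\quad\mbox{for all }\psi\in C_c^\infty(X').
\end{equation}
\end{proposition}

\begin{proof}
If $\mathcal S$ is empty, take $X'=\Sigma$ and $\delta=1$. Otherwise $d\ge7$ and $\mathcal H^{d-5}(\mathcal S)=0$. We use two large constants $K$ and $\Lambda$. They are specified below and do not depend on the cover chosen in the first step.

\textbf{A Superharmonic Function.} Put $\Delta_\rho=\rho^{-1}\dv_\Sigma(\rho\nabla\,\cdot\,)$. For $p\in\mathcal S$ let $r$ be the distance to $p$ in the ambient manifold. Let $\gamma_p\ge0$ be the function $r^{3-d}$, cut off at a fixed small radius. Since $H$ is bounded, $\Delta_\rho r^2=2d+O(r)$ on $\Sigma$, and $|\nabla r|\le1$. Near $p$ this gives
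\[\Delta_\rho\,r^{3-d}\le-(d-3)\,r^{1-d}+C\,r^{2-d}.\]
Hence $\Delta_\rho\gamma_p\le C_K-K\gamma_p$ on $\Sigma$, with $C_K$ independent of $p$.

Cover $\mathcal S$ by finitely many ambient balls $B_{r_i}(p_i)$, $p_i\in\mathcal S$, and put
\[w=\Lambda\sum_ir_i^{d-5}\,\gamma_{p_i}.\]
On $B_{2r_i}(p_i)$ the $i$-th summand is at least $2^{3-d}\Lambda r_i^{-2}$. We can make $\sum r_i^{d-5}$ as small as we like. So we can arrange that
\[\Delta_\rho w\le\kappa-Kw,\qquad\bigcup_iB_{2r_i}(p_i)\subset\{w>1\},\qquad\{w\ge1\}\subset\mathcal U .\]
Put $\lambda=|\nabla\log(1+w)|$. Expanding $\int\rho\,|2\nabla\psi-\psi\nabla\log(1+w)|^2\ge0$ and integrating by parts, we get the Hardy inequality
\begin{equation}\label{hardy}
\int_\Sigma2\rho\,|\nabla\psi|^2\ge\int_\Sigma\rho\,\Big(\frac{\lambda^2}2+\frac{Kw}{1+w}-\kappa\Big)\psi^2\quad\mbox{for all }\psi\in C_c^\infty(\Sigma).
\end{equation}

\textbf{The Shield.} Choose smooth functions $\zeta_i$ supported in $B_{2r_i}(p_i)$, equal to $1$ on $B_{r_i}(p_i)$, with $|\nabla\zeta_i|\le2/r_i$. Put $\zeta=\sum\zeta_i^2$ and $X'=\Sigma\cap\{\zeta<1\}$. On $X'$ we have
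\[|\nabla\zeta|^2\le4\sum_i|\nabla\zeta_i|^2\le2^{d+1}\,w/\Lambda .\]
Choose a smooth $\phi:[0,\infty)\to(0,1]$ with $\phi=1$ on $[0,1]$ and
\[-\frac1{2(1+t)}\le(\log\phi)'(t)\le0,\]
with equality on the left for $t\ge3$. Then $\phi(t)\le2/\sqrt{1+t}$. We define
\[\delta=(1-\zeta)^2\,\phi(w).\]
This function equals $1$ on $\{w<1\}$. If $\Lambda$ is large in terms of $c$ and $d$, then
\[|\nabla\delta|\le2\phi(w)|\nabla\zeta|+\delta\lambda/2\le c/8+\delta\lambda/2 .\]

\textbf{The Inequality.} On $\{w\ge1\}$ we have $|v|\ge c$. Put $t=|v|/\delta$, so that $1/\delta\le t/c$. From (\ref{quot}), (\ref{tame}) and $t\lambda\le(t^2+\lambda^2)/2$ we obtain
\[V(v/\delta)\ \ge\ t^2-\frac{2\|dv\|}\delta-\frac{t^2}4-t\lambda\ \ge\ \frac{t^2}4-2C\Big(\frac tc+t^{3/2}\Big)-\frac{\lambda^2}2\ \ge\ -C_1-\frac{\lambda^2}2 .\]
Here $C_1$ depends only on $c$ and on the constant in (\ref{tame}). We take $K=2\,(C_1+\sup|G|+2\kappa)$. Then
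\[G+V(v/\delta)+\frac{\lambda^2}2+\frac{Kw}{1+w}\ge2\kappa\]
on $\{w\ge1\}$. On $\{w<1\}$ the same holds by \ref{her}(1). Adding (\ref{stab}) and (\ref{hardy}) now gives (\ref{goal}).

\textbf{Degree and Tameness.} The zeros of $v$ lie in $\{w<1\}$, where $\zeta=0$ and $\delta=1$. So \ref{her}(3) also holds for $v/\delta$ on $X'$.

The closure of $X'$ in $N$ is compact and misses $\mathcal S$. In particular $\nabla\delta$ is bounded on $X'$. A sequence leaving all compact subsets of $X'$ has a subsequence along which $|h'|\to T$ or $\zeta\to1$. In the first case $|v|\to\infty$. In the second case $\delta\to0$ and $\nabla\delta\to0$, while $|v|\ge c$. In both cases $|v/\delta|\to\infty$, and (\ref{quot}) and (\ref{tame}) give
\[\frac{\|d(v/\delta)\|}{|v/\delta|^2}\le\frac{\delta\,\|dv\|}{|v|^2}+\frac{|\nabla\delta|}{|v|}\longrightarrow0 .\]
Thus $v/\delta$ is tame and has odd degree.
\end{proof}

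\head{Proof of Theorems 1 and 2} Integration by parts shows that the left side of (\ref{goal}) equals
\[\int_{X'}4|\nabla(u\psi)|^2+\big(S_\Sigma+V(v/\delta)\big)(u\psi)^2 ,\]
and the right side is $\kappa\int_{X'}(u\psi)^2$. By \ref{weight} there is a weight which makes $X'$, with the induced metric and the map $v/\delta$, a positive well of dimension $n-1$. Since there is none in dimension $0$, Theorem 2 follows by induction. Together with \ref{reduce}, it proves Theorem 1. \qed

\end{document}
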